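\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{In three dimensions the toothpaste is\\ exponentially hard to put back}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the corner growth model in $\ZZ^d$, in which cells are added at rate $p$ and removed at rate $1-p$, started from the empty corner $O$. For $d=2$ this is the exclusion process, and Ferrari and Martin showed that at $p=1/2$ the probability of being at $O$ at time $t$ is $e^{-\Theta(\sqrt t)}$. We prove that for every $d\geq3$ it is exponentially small in $t$. Equivalently, the graph Laplacian on the set of all plane partitions has spectrum bounded away from zero. The rate of decay, which is continuous in $p$ when $d=2$, therefore jumps at $p=1/2$ when $d\ge3$. For $d=3$ and $p=1/2$ we deduce that the volume at time $t$ has order exactly $t^{3/2}$, while the bridge only reaches volume $o(t^{3/2})$. We also obtain exponential tails, with a rate independent of the size, for the lifetime of a zero-temperature Ising droplet.
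\end{abstract}

\section{Introduction}

If the corner of a crystal is left to melt, how likely is it to be intact at time $t$, and how far has it melted in the meantime if it is? Ferrari and Martin \cite{FM} studied these questions in two dimensions, where the boundary of the crystal evolves as a simple exclusion process. Here we treat all higher dimensions.

Let $\NN=\{1,2,\dots\}$. A state is a finite set $\phi\subset\NN^d$ of cells which is closed downwards in the coordinatewise order. These are Young diagrams for $d=2$ and plane partitions for $d=3$. Each cell that can be added is added at rate $p$, and each cell that can be removed is removed at rate $1-p$. We write $X_t$ for the state at time $t$, with $X_0=O$, the empty set. The volume $D(\phi)$ of a state is also its graph distance from $O$, and we put $D_t=D(X_t)$. Unless we say otherwise, $p=1/2$. The process is then the zero-temperature Glauber dynamics of the Ising model, started with an orthant of minus spins.

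For $d=2$, it is shown in \cite{FM} that $-\log\PP(X_t=O)$ has order $\sqrt t$. The \textit{bridge}, that is, the process conditioned on $X_t=O$, reaches volume of order $t$, as the unconditioned process does. For general $p$ the exponential rate of decay of $\PP(X_t=O)$ is $(2p-1)_+$. These results rest on the fact that a Young diagram has exactly one more addable cell than it has removable cells, and on negative dependence for symmetric exclusion. Neither tool is available for $d\ge3$.

Our main result is that for $d\geq3$ there is $\lambda_d>0$ with
\[
\PP(X_t=O)=e^{-\lambda_dt+o(t)}
\]
(Theorem \ref{return}). In particular the rate of decay is discontinuous at $p=1/2$. This comes from a Poincar\'e inequality for counting measure on all plane partitions (Theorem \ref{poincare}): for every finitely supported $f$,
\[
\sum_\phi f(\phi)^2\le C\sum_{\phi\sim\phi'}\big(f(\phi)-f(\phi')\big)^2 .
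\]
For $d=3$ we deduce that, outside an event of exponentially small probability, $D_t$ has order $t^{3/2}$ and $X_t$ contains a cube of side of order $\sqrt t$ (Theorem \ref{volume}). This diffusive growth is predicted in the physics literature \cite{OK}. The bridge only reaches volume $o(t^{3/2})$ (Theorem \ref{bridge}), so in contrast to the planar case, the conditioning changes the scale of the process.

The closest earlier results concern the typical behaviour of three-dimensional interfaces. Caputo, Martinelli, Simenhaus and Toninelli \cite{CMST} showed that an Ising cube of side $L$ disappears in time $L^2(\log L)^{O(1)}$ with probability $1-O(1/L)$. Lacoin \cite{Lacoin} extended the upper bound to $d\geq4$. Equilibration times $L^{2+o(1)}$ for lozenge tilings were obtained in \cite{CMT,LT,AT}. These bounds all lose at least a logarithm. We need a large deviation estimate which loses only a constant, because $d=3$ is the critical dimension for the problem (see Section \ref{further}).

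The droplet theory of Huse and Fisher \cite{HF} predicts a similar change from stretched exponential to exponential relaxation between two and three dimensions. In that direction, Corollary \ref{ising} shows that the cube survives to a time $t\ge CL^2$ with probability $e^{-\Theta(t)}$, uniformly in $L$. It also shows that the spectral gap with plus boundary condition has order one at inverse temperatures $\beta\ge C\log L$. The order of that gap was left open in \cite{CMST}, where the lower bound $c/L$ was proved.

The proof follows the convex hull argument behind Willmore's inequality and the Alexandrov--Bakelman--Pucci estimate. Every plane partition is touched from below by planes of all slopes in a fixed disc. We show that holding the surface down at a place where these slopes spread over a distance $s$ costs at least $cs^2$ per unit time. Since the slopes fill a two-dimensional region, the costs add up to a constant. The local estimate uses Wilson's analysis \cite{Wilson} of the column dynamics of Luby, Randall and Sinclair \cite{LRS}. It also uses an idea of Laslier and Toninelli \cite{LT}, namely comparison with small pieces of a random boxed plane partition, and a lattice version of Serrin's proof \cite{Serrin} of the planar Harnack inequality.

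Section \ref{prelim} contains notation and general facts. Section \ref{slab} proves a regularity estimate in equilibrium, and Section \ref{wedge} uses it to bound the local cost. The costs are added up in Section \ref{global}. Consequences are drawn in Section \ref{distance}, and Section \ref{further} lists some open questions.

\section{Notation and preliminaries}\label{prelim}

We write $c,C$ for positive constants that may change from line to line. For a function $f$ on the vertices of a graph $G$, let $\|f\|^2=\sum f^2$, and let $\cE_G(f)$ be the sum of $(\nabla f)^2$ over the edges of $G$. We drop the subscript when $G$ is the graph of all states. Define
\[
\lambda_d=\inf\frac{\cE(f)}{2\|f\|^2},
\]
where the infimum is over non-zero finitely supported $f$. Put $p_t(\phi)=\PP(X_t=\phi)$. Since $p=1/2$, the transition probabilities are symmetric.

\begin{lemma}\label{degree}
A state $\phi$ has at most $C(1+D(\phi))^{(d-1)/d}$ neighbours. In particular the process does not explode.
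\end{lemma}
\begin{proof}
No two addable cells lie on a line parallel to an axis. So at most $L^{d-1}$ of them lie in $\{1,\dots,L\}^d$. Each of the others has $L$ cells of $\phi$ behind it in some coordinate direction, so there are at most $dD(\phi)/L$ others. The same holds for removable cells. Take $L$ of order $(1+D(\phi))^{1/d}$.
\end{proof}

The next lemma is Davies' method \cite{Davies}.

\begin{lemma}\label{davies}
Let $b(\phi)=(1+D(\phi))^{(d+1)/2d}$. For all $\theta\geq0$,
\begin{equation}\label{weighted}
\|e^{\theta b}p_t\|\leq\exp\big(\theta-\lambda_dt+C\theta^2e^\theta t\big).
\end{equation}
Moreover $p_t(O)\leq e^{-\lambda_dt}$, and $t^{-1}\log p_t(O)\to-\lambda_d$.
\end{lemma}
\begin{proof}
We have $|\nabla b|\le1$, and by Lemma \ref{degree} the sum of $(\nabla b)^2$ over the edges at any state is bounded. Kill the process on leaving a finite set, and let $f=e^{\theta b}p_t$ for the killed process. Then
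\[
\frac{d}{dt}\|f\|^2=-\cE(f)+2\sum_{\phi\sim\phi'}\big(\cosh(\theta\nabla b)-1\big)f(\phi)f(\phi')
\leq 2(-\lambda_d+C\theta^2e^\theta)\|f\|^2.
\]
Letting the set grow gives (\ref{weighted}), and so $p_t(O)=\|p_{t/2}\|^2\leq e^{-\lambda_dt}$. The matching lower bound follows from the Perron--Frobenius theorem for the process killed on leaving $\{D\leq n\}$, whose principal eigenvalue tends to $\lambda_d$.
\end{proof}

From here until the end of the proof of Theorem \ref{poincare}, $d=3$. Points of $\ZZ^2$ are called sites, and paths are nearest-neighbour paths. We write $B(x,r)$ for the set of sites within Euclidean distance $r$ of $x\in\mathbb R^2$, and $\partial U$ for the set of sites outside $U$ adjacent to $U$.

A \textit{surface} is a function $\phi:\ZZ^2\to\ZZ\cup\{+\infty\}$ which is non-increasing in each coordinate. We identify a plane partition with its column heights on $\NN^2$, extended by $+\infty$ elsewhere. A \textit{flip} changes one height by $\pm1$.

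Given a finite set $U$, a surface $\xi$, a floor $a$ and a ceiling $b$, consider the surfaces which equal $\xi$ off $U$ and satisfy $a\le\phi\le b$ on $U$. The \textit{flip chain} makes each flip that stays in this set at rate 1. If $\xi$ is finite-valued, the set is finite, and any two members are joined by a sequence with exactly $|\phi(x)-\phi'(x)|$ flips at each $x$. (Pass through $\phi\wedge\phi'$. To go from a lower surface to a higher one, always raise a site of disagreement with $x_1+x_2$ minimal.)

\begin{lemma}\label{monotone}
Suppose that $a'\le a$ and $b'\le b$ on $U$, and $\xi'\leq\xi$ on $\partial U$. Then the two flip chains can be coupled so that the inequality $\phi'\le\phi$ on $U$ is preserved. If $\xi,\xi'$ are finite-valued and both sets are non-empty, their uniform distributions are stochastically ordered on $U$.
\end{lemma}
\begin{proof}
Attempt the same flips in both chains. Suppose $\phi'(x)=\phi(x)$. If $\phi'$ can go up at $x$ then so can $\phi$, and if $\phi$ can go down then so can $\phi'$. For the second claim, start from the minimum and maximum on $U$ of any two members and let time tend to infinity.
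\end{proof}

\section{Equilibrium in a slab}\label{slab}

\subsection{Saddle-shaped barriers}

We use three known facts about a uniformly random plane partition $g_N$ in an $N\times N\times2N$ box.

\begin{enumerate}[(F1)]
\item It has a limit shape $\Phi$, symmetric in the two coordinates. In the open \textit{liquid region}, $\Phi$ is analytic, has negative partial derivatives, and solves the Euler--Lagrange equation of the surface tension. At a point with normal $(1,1,1)$ that equation says that the mean curvature is zero. See \cite{CLP,CKP} and \cite[Sections 2.2 and 3.2]{LT}.
\item The numbers $g_N(i,i)-i$ lie in an interval of $3N$ integers. If this is rescaled to $[-1,1]$, the liquid part is $\zeta^2<8/9$, and there the limiting proportion of integers occupied is $\frac2\pi\arctan\big((8-9\zeta^2)^{-1/2}\big)$ \cite{CLP}.
\item For any $\eta,n>0$ and any compact subset of the liquid region, with probability $1-O(N^{-n})$ we have $|g_N(x)-N\Phi(x/N)|\leq N^\eta$ whenever $x/N$ is in that subset. See \cite[Theorem 3.10]{AH}, and also \cite{Petrov,LT}. (The statement there is for the tiling height function. It transfers to column heights because the slopes are non-degenerate.)
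\end{enumerate}

Let $\Gamma_k$ be the open disc of radius $k\eps_1$ about $(1,1)$, for $k=1,\dots,4$. The constants $\eps_1\in(0,1/8)$ and $\kappa\in(0,1/4)$ are fixed by the next lemma. An \textit{$R$-saddle} is a polynomial of degree at most two whose Hessian has eigenvalues $\mu$ and $-\kappa\mu$, where $0\le\mu\leq R^{-3/2}$.

\begin{lemma}\label{reference}
One can choose $\eps_1$ and $\kappa$ so that the following holds for any $\eta,n>0$ and all large $R$. Let $\psi$ be an $R$-saddle and $y$ a site with $-\nabla\psi(y)\in\Gamma_4$. There is a random finite-valued surface $g$, uniformly distributed given its values off $B(y,3R)$, such that with probability at least $1-R^{-n}$,
\[
g\leq\psi\text{ on }B(y,3R)\qquad\text{and}\qquad g(y)>\psi(y)-R^\eta.
\]
\end{lemma}
\begin{proof}
The proportion in (F2) equals $1/(1-\partial_1\Phi-\partial_2\Phi)$ at the corresponding point of the diagonal. At $\zeta=\sqrt5/3$ it takes the value $1/3$, with non-zero derivative. So there is a liquid point where $\nabla\Phi=-(1,1)$ and the Hessian is non-zero. By (F1) the second fundamental form there has trace zero. It is therefore non-degenerate, and negative on two opposite sectors of angle $90^\circ$ in the tangent plane.

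Permuting the three axes cyclically gives two more boxes, and rotates these sectors by $\pm120^\circ$. The six open sectors cover all directions. Now apply the inverse function theorem and compactness. If $\eps_1$ is small, then for any $q\in\Gamma_4$ and any orthonormal pair $w,w'$, one of the three limit shapes has a point $z$ with gradient $-q$ and with Hessian $M$ satisfying $M(w',w')\leq-c$. Here $z$ ranges over a compact subset of the liquid region. Since $M$ is bounded, there are constants $C_0$ and $\kappa$ such that
\[
M\leq C_0\,(w\otimes w-\kappa\,w'\otimes w').
\]

Take $q=-\nabla\psi(y)$, and let $w,w'$ be eigenvectors of the Hessian of $\psi$ for $\mu,-\kappa\mu$. We may assume $\mu\geq R^{-2}$, since increasing $\mu$ to that value changes $\psi$ by $O(1)$ on $B(y,3R)$. Put $N=\lceil C_0/\mu\rceil$, so that $cR^{3/2}\leq N\leq CR^2$. Translate the corresponding random boxed plane partition so that a site nearest to $Nz$ goes to $y$, and extend it monotonically to $\ZZ^2$. On $B(y,3R)$ the Taylor remainder of the rescaled limit shape is $O(R^3/N^2)=O(1)$. So by (F3), with probability $1-O(N^{-n-1})$, the translated surface lies below $\psi+h+CN^{\eta/3}$ on this ball and above $\psi(y)+h-CN^{\eta/3}$ at $y$, for a deterministic constant $h$. Subtract a suitable integer.
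\end{proof}

Let $P$ be an affine function with $-\nabla P\in\Gamma_3$, let $K\ge1$, and let $Q$ be a ball. We always write
\[
v=\phi-P.
\]
A \textit{slab space} on $Q$ is a non-empty set $\cS$ consisting of all surfaces with prescribed finite values off $Q$ and with $0\leq v\leq3K$ on $Q\cup\partial Q$. It is a graph under flips, and $\pi$ denotes its uniform distribution. Fixing the heights outside a smaller ball splits $\cS$ into slab spaces on that ball. All estimates in this section are uniform over slab spaces.

\begin{lemma}\label{paths}
Let $\eta,n>0$, let $R$ be large, and let $B=B(x,R)\subset Q$. Let $\psi$ be an $R$-saddle with $|\nabla\psi|\le R^{-1/4}$ and $\psi\leq3K$ on $B$. With $\pi$-probability at least $1-R^{-n}$, every $y\in B$ with $v(y)\leq\psi(y)-R^\eta$ is joined to $\partial B$ by a path in $B\cup\partial B$ at all of whose sites $v<\psi$.
\end{lemma}
\begin{proof}
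Let $Z$ be the set of sites joined to $\partial B$ by such a path. Let $U$ be the set of sites of $B$ neither in $Z$ nor adjacent to it. Each possible value of $Z$ is determined by the heights off the corresponding $U$. Also $v\geq\psi$ on $\partial U$, and any site of $B\setminus Z$ where $v<\psi$ belongs to $U$.

Fix $y$, and apply Lemma \ref{reference} to $P+\psi$ with $n+3$ in place of $n$. Condition $g$ to lie below $P+\psi$ on $B\cup\partial B$. Given $Z$ and the heights off $U$, Lemma \ref{monotone} shows that $\phi$ dominates this conditioned surface on $U$, since its boundary values, floor and ceiling are all higher. So the probability that $y\in U$ and $v(y)\leq\psi(y)-R^\eta$ is at most $2R^{-n-3}$. Sum over $y$.
\end{proof}

The symmetry $\phi(x)\mapsto-\phi(-x)$ preserves slopes and turns the slab upside down. So for a constant $h\ge0$ we also have that, with the same probability, every $y\in B$ with $v(y)\geq h+R^\eta$ is joined to $\partial B$ by a path on which $v>h$.

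\subsection{Decay of oscillation}

Write $\osc(x,r)$ for the difference between the maximum and the minimum of $v$ on $B(x,r)$.

\begin{lemma}\label{decay}
There is $c_0>0$ such that for any $\eta,n>0$ and all large $r$, if $B(x,8r)\subset Q$ and $r^\eta\leq H\leq r^{1/3}$, then
\[
\pi\big(\osc(x,8r)\leq H,\ \osc(x,r)>(1-c_0)H\big)\leq r^{-n}.
\]
\end{lemma}
\begin{proof}
Condition on the heights off $B(x,7r)$. If $\osc(x,8r)\le H$, the minimum $m$ of $v$ on $B(x,8r)$ has only $O(r^3)$ possible values. We use Lemma \ref{paths}, with exponent $\eta/2$, in balls inside $B(x,7r)$ of radius comparable to $r$. Each ball and saddle will be specified by $m$, at most two sites, and one of boundedly many multiples of $H$. By a union bound we may assume that the conclusion of Lemma \ref{paths} holds in all these cases. The rest of the argument is deterministic.

We may suppose that $v(y_0)>m+3H/4$ for some $y_0\in B(x,r)$, since otherwise $\osc(x,r)\le 3H/4$. In particular $m+H/2\le3K$. We shall show that $v\geq m+cH$ on $B(x,r)$, which is enough.

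\medskip\noindent\textit{Claim.} Let $\gamma$ be a path whose endpoints have midpoint $o$ and are at distance $2\ell$, with $\ell$ comparable to $r$. Suppose that $\gamma\subset B(o,9\ell)$, that $B(o,10\ell)\subset B(x,7r)$, and that $v\geq m+h$ on $\gamma$, where $h\leq H/2$ is a fixed positive multiple of $H$. Then $v\geq m+\kappa h/1000$ on $B(o,\kappa\ell/8)$.

\medskip
Take orthogonal coordinates $(z_1,z_2)$ centred at $o$, in units of $\ell$, in which the endpoints are $(0,\pm1)$. Put
\[
w_\pm=\pm z_1+z_1^2-\kappa z_2^2+\kappa/2,\qquad \psi_\pm=m+hw_\pm/120.
\]
The functions $\psi_\pm$ are $10\ell$-saddles with gradient $O(r^{-2/3})$. They are less than $m+h$ on $B(o,10\ell)$ and its boundary, and at least $m+\kappa h/480$ on $B(o,\kappa\ell/8)$.

Suppose the claim fails at $y$. Then there are paths $\gamma_\pm$ from $y$ to $\partial B(o,10\ell)$ on which $m\leq v<\psi_\pm$. They avoid $\gamma$, and $w_\pm>0$ on $\gamma_\pm$. Now $w_+\leq-1/8$ on the line $z_1=-1/2$, and $w_+\leq-\kappa/2$ where $-1\le z_1\leq0$ and $|z_2|\geq1$. So $\gamma_+$ avoids the two rays $\{z_1=0,|z_2|\geq1\}$, and meets the circle $|z|=10$ at a point with $z_1>0$. In the same way $\gamma_-$ avoids the rays and meets the circle at a point with $z_1<0$. But $\gamma$ and the rays separate these two half-circles in the disc. This contradiction proves the claim.

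By the remark after Lemma \ref{paths}, there is a path from $y_0$ to $\partial B(y_0,r)$ on which $v>m+H/2$. The claim gives $v\geq m+cH$ on a ball $B(o,\varrho)$ with $\varrho\geq\kappa r/16$ and $|o-x|\leq2r$.

It remains to enlarge this ball. Put $a=\kappa/32$. Consider a segment of length $2a\varrho$ which is tangent at its midpoint to the circle of radius $(1-a^2)\varrho$ about $o$. It lies inside the disc of radius $\varrho$, at distance of order $\varrho$ from the boundary. Apply the claim to lattice approximations of all such segments. The resulting balls have radius $4a^2\varrho+O(1)$, so $v\geq m+c'H$ on $B(o,(1+a^2)\varrho)$. After a bounded number of repetitions the radius exceeds $3r$, and the ball contains $B(x,r)$.
\end{proof}

Fix $\alpha\in(0,1/4]$ with $8^{-\alpha}\geq1-c_0$, and put $\delta=\alpha/100$. For $\phi\in\cS$ and $x\in Q$, let $m_x(\phi)\leq3K+1$ be the number of values that the height at $x$ can take in $\cS$ when all other heights are fixed.

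\begin{lemma}\label{holder}
Let $x$ be a site with $B(x,R)\subset Q$, where $R\geq K^{1/\alpha}$. For any $n$ and $1\leq r\leq R$,
\[
\pi\big(\osc(x,r)>\omega(r)\big)\leq C_nr^{-n},\qquad\text{where }\ \omega(r)=3K(8r/R)^\alpha+r^{\delta/2}.
\]
Moreover $\pi(m_x^4)\leq C$.
\end{lemma}
\begin{proof}
If $r>R/8$ then $\omega(r)\geq3K$ and the event is empty. We also have $\omega(r)\geq(1-c_0)\omega(8r)$ and $r^{\delta/2}\leq\omega(8r)\leq Cr^\alpha$. So for large $r$ we can apply Lemma \ref{decay} at the radii $r,8r,8^2r,\dots$ up to $R/8$, and add the error probabilities. Bounded $r$ is covered by the constant. Finally $m_x\leq\osc(x,r)+C$ for every $r\geq1$, so $\pi(m_x>Cr^\alpha)\leq C_nr^{-n}$ for $r\le R$, while always $m_x\leq4R^\alpha$.
\end{proof}

\section{The cost of holding down a wedge}\label{wedge}

In this section $\rho$ is large, and
\[
K=\rho^\delta,\qquad s=K/\rho.
\]
Note that $K\leq\rho^{1/400}$ and $K^{1/\alpha}=\rho^{1/100}$.

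\subsection{Lipschitz observables}

\begin{lemma}\label{wilson}
Let $\cS$ be a slab space on a ball $Q$ of radius $r\geq1$, and let $G$ be a function on $\cS$.
\begin{enumerate}[(i)]
\item $\|G-\pi G\|^2\leq Cr^2K^2\cE_\cS(G)$.
\item If $W$ changes by at most $b$ in each flip, then
\[
\sum G^2(W-\pi W)\leq Cr^2b\;\cE_\cS(G)^{1/2}\Big(\sum G^2\sum_{x\in Q}m_x^4\Big)^{1/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the chain which resamples each height uniformly from its $m_x$ allowed values at rate 1. We recall Wilson's coupling argument \cite{Wilson}. With the origin at the centre of $Q$, give a flip at $x$ the length $\cos((x_1-x_2)/2r)\in[1/2,1]$.

Couple the chains started from $\phi$ and $\phi+1_y$ monotonically. An update at $y$ removes the discrepancy. The top of the allowed interval at $y+e_1$ can differ only if $\phi(y)<\phi(y+e_1-e_2)$. The bottom of the allowed interval at $y-e_2$ can differ only if $\phi(y)\geq\phi(y+e_1-e_2)$. So these two sites together create expected discrepancy at rate at most $1/2$, and both have $x_1-x_2=y_1-y_2+1$. The same holds for the other two neighbours, with $y_1-y_2-1$. Hence the expected distance contracts at rate $1-\cos(1/2r)\geq c/r^2$.

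By path coupling, the semigroup $T_t$ of this chain multiplies Lipschitz constants for this distance by at most $e^{-ct/r^2}$. In particular its spectral gap is at least $c/r^2$. Its Dirichlet form with respect to counting measure is
\[
\mathcal D(g,h)=\sum_I|I|\operatorname{Cov}_I(g,h).
\]
Here $I$ runs over the sets of $m_x$ surfaces obtained by fixing all heights but the one at a site $x$, and the covariance is uniform on $I$. Since $\operatorname{Var}_I(G)\leq|I|\sum_I(\nabla G)^2$, we get (i).

For (ii), the function $V=\int_0^\infty T_t(W-\pi W)\,dt$ changes by at most $Cr^2b$ in a flip. So
\[
\sum G^2(W-\pi W)=\mathcal D(G^2,V)\leq Cr^2b\sum_I|I|^2\sum_I|\nabla(G^2)|,
\]
where the inner sum is over the flips within $I$. Now use the Cauchy--Schwarz inequality.
\end{proof}

Replacing $m_x$ by its maximum in (ii) would lose a power of $K$. Lemma \ref{holder} lets us avoid this.

\begin{lemma}\label{deviation}
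Let $\cS$ be a slab space on a ball $Q$ of radius $r\in[\rho^{1/4},\rho]$. Let $K^{-1/8}\leq\theta\leq1$ and $K^{3/4}\leq a\leq K^2$. If $W$ changes by at most $(\theta r)^{-2}$ in each flip, then for any $f$ on $\cS$,
\[
\sum_{W\geq\pi W+a}f^2\leq\frac{Cr^2}{\theta^4a^2}\,\cE_\cS(f)+C\rho^{-20}\|f\|^2.
\]
\end{lemma}
\begin{proof}
Put $R=K^{1/\alpha}$, and let $x$ be a site with $B(x,R)\subset Q$. Split $\cS$ into slab spaces $\cS'$ on $B(x,R)$. On each of them write a function $G$ as its mean plus a remainder. Lemmas \ref{holder} and \ref{wilson}(i) give
\[
\sum_{\cS'}G^2m_x^4\leq C\sum_{\cS'}G^2+CK^6R^2\cE_{\cS'}(G).
\]
The remaining sites of $Q$ contribute at most $CrRK^4\leq Cr^2$ to $\sum_xm_x^4$. Since $K^6R^4\le\rho^{1/10}$, summing over $x$ gives
\[
\sum G^2\sum_{x\in Q}m_x^4\leq Cr^2\|G\|^2+C\rho^{1/10}\cE_\cS(G).
\]
If $G$ is supported on $\{W\geq\pi W+a/2\}$, Lemma \ref{wilson}(ii) now yields
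\[
a\|G\|^2\leq C\theta^{-2}\big(r\|G\|\cE_\cS(G)^{1/2}+\rho^{1/20}\cE_\cS(G)\big).
\]
As $a\rho^{1/20}\leq r^2$, it follows that
\begin{equation}\label{dirichlet}
\|G\|^2\leq C\Lambda\,\cE_\cS(G),\qquad\Lambda=r^2\theta^{-4}a^{-2}.
\end{equation}

Let $N=\lceil10/\delta\rceil$ and $a_i=a/2+ia/2N$. Let $S_i$ be the sum of $f^2$ over $\{W\geq\pi W+a_i\}$. Let $\chi$ be the function of $W-\pi W$ which is $0$ below $(a_i+a_{i+1})/2$, is $1$ above $a_{i+1}$, and is linear in between. Then $|\nabla\chi|\leq C(\theta r)^{-2}/a$, and $\nabla\chi$ vanishes unless both ends of the edge are counted in $S_i$. Each surface has at most $Cr^2$ neighbours. So (\ref{dirichlet}) with $G=\chi f$ gives
\[
S_{i+1}\leq C\Lambda\,\cE_\cS(f)+C\theta^{-8}a^{-4}S_i\leq C\Lambda\,\cE_\cS(f)+CK^{-2}S_i.
\]
Iterate $N$ times, and note that $K^{-2N}\leq\rho^{-20}$.
\end{proof}

\subsection{Wedges}

A \textit{wedge} of scale $\rho$ is specified by a centre $y\in\mathbb R^2$, a height $z$, a slope $q\in\Gamma_3$ and a vector $w$ with $|w|=s$. We put $B=B(y,\rho)$ and
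\[
P(x)=z-q\cdot(x-y),\qquad F(x)=P(x)+|w\cdot(x-y)|.
\]
Consider the plane partitions with $\phi\geq F$ on $B\cup\partial B$. For such a $\phi$, call $x\in B$ \textit{active} if $v(x)\leq3K$. Join two of these plane partitions if they differ by a flip at a site active for both. The components of the resulting graph are the \textit{classes} of the wedge. Within a class the active sites are fixed, and so are the heights at all other sites.

Say that $\phi$ \textit{touches} at $x$ if $x\in B(y,\rho/8)$ and $v(x)\leq\kappa K/64$. Let $\mathcal T$ be the event that it touches somewhere.

\begin{proposition}\label{local}
For all large $\rho$, every class $\cC$ of a wedge of scale $\rho$, and every $f$,
\begin{equation}\label{localeq}
\sum_{\cC\cap\mathcal T}f^2\leq Cs^{-2}\cE_\cC(f)+\rho^{-10}\sum_\cC f^2.
\end{equation}
\end{proposition}
\begin{proof}
Let $\cS$ be the slab space on $B$ with outside values $\lceil F\rceil$. For $a>0$, the supremum of $(a\sum_{\mathcal T}f^2-\cE_\cC(f))/\|f\|^2$ over functions on $\cC$ is, by the Feynman--Kac formula,
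\[
\lim_{t\to\infty}\frac1t\log\mathbb E\exp\Big(a\int_0^t1_{\mathcal T}(\phi_u)\,du\Big),
\]
where $(\phi_u)$ is the flip chain on $\cC$. The same holds for $\cS$. The event $\mathcal T$ is decreasing, and by Lemma \ref{monotone} the chain on $\cC$ dominates the chain on $\cS$ started from $\lceil F\rceil$. (At inactive sites, regard the fixed height as both floor and ceiling.) So it is enough to prove (\ref{localeq}) with $\cS$ in place of $\cC$.

First we show that in equilibrium the surface lifts off the crease of the wedge. Take orthogonal coordinates $(z_1,z_2)$ centred at $y$, in units of $\rho$, with the first axis along $w$. Then $v\geq K|z_1|$ on $\partial B$. The $\rho$-saddle
\[
\psi=\tfrac K2\big(z_1^2-\kappa z_2^2+\kappa/4\big)
\]
is at most $K|z_1|$ on $\partial B$, as one checks separately for $|z_2|\geq1/2$ and $|z_2|<1/2$. So the paths in Lemma \ref{paths} cannot exist. Since $\psi\geq3\kappa K/32$ on $B(y,\rho/4)$ and $v\geq0$, we get
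\begin{equation}\label{lift}
\pi(v(x))\geq\kappa K/16\qquad\text{for }x\in B(y,\rho/4).
\end{equation}

The surface might touch by means of a narrow spike, so we have to look at all smaller scales. Consider the dyadic squares $S$ which meet $B(y,\rho/8)$ and have side $\ell\in[\rho^{1/4},\sigma\rho]$, where $\sigma$ is a small constant. Let $v_S$ be the average of $v$ on $S$, and let $S^+$ be the parent of $S$. Put
\[
\theta_\ell=(\ell/\rho)^{\delta/8}\geq K^{-1/8},
\]
and let $Q_S$ be a ball of radius $\ell/\theta_\ell$ centred at a site of $S$. For small $\sigma$ we have $S\subset B(y,\rho/4)$, $\theta_\ell\le1/3$ and $S^+\subset Q_S\subset B$. Apply Lemma \ref{holder} with $r=3\ell$. Given the heights off $Q_S$, the mean of $v_{S^+}-v_S$ is at most
\[
CK\theta_\ell^\alpha+CK^{1/2}\leq C_1K\theta_\ell^\alpha=:a_\ell,
\]
with $C_1\ge1$ independent of $\sigma$. Fix $\sigma$ so small that $2\sum_\ell a_\ell\leq\kappa K/128$.

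If $\phi$ touches at $x$, then by following the squares containing $x$ we see that one of these events occurs:
\begin{itemize}
\item[(a)] some square of the largest size has $v_S\leq\kappa K/32$;
\item[(b)] some square of a smaller side $\ell$ has $v_{S^+}-v_S\geq2a_\ell$;
\item[(c)] on some square of the smallest size, $v$ oscillates by at least $K^{3/4}$.
\end{itemize}
We bound the sum of $f^2$ over each event. There are $O(\rho^2)$ squares, and each produces an error term $C\rho^{-20}\|f\|^2$. These total less than $\rho^{-10}\|f\|^2$, so we only track the coefficient of $\cE_\cS(f)$.

For (a) there are boundedly many squares. Use (\ref{lift}) and Lemma \ref{deviation} on $B$, with $W=-v_S$, $a=\kappa K/32$ and $\theta=\ell/\rho\geq\sigma/2$. The coefficient is at most $C\rho^2/K^2=Cs^{-2}$.

For (b), split $\cS$ into slab spaces on $Q_S$. Use Lemma \ref{deviation} with $W=v_{S^+}-v_S$, $a=a_\ell$ and $\theta=\theta_\ell$. Each site lies in at most $C\theta_\ell^{-2}$ of the balls $Q_S$ with given $\ell$. So the coefficient is at most
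\[
C\sum_\ell\ell^2\theta_\ell^{-8-2\alpha}K^{-2}\leq Cs^{-2}\sum_\ell\ell/\rho\leq Cs^{-2}.
\]

For (c), split $\cS$ into slab spaces $\cS'$ on a ball of radius $\rho^{1/2}$ centred at a site of $S$. In each of them the event has probability at most $C\rho^{-20}$, by Lemma \ref{holder} with $r=2\ell$. Write $f$ as its mean plus a remainder and use Lemma \ref{wilson}(i). The sum of $f^2$ over the event is then at most $C\rho K^2\cE_{\cS'}(f)+C\rho^{-20}\sum_{\cS'}f^2$. Each site lies in at most $C\rho^{1/2}$ of these balls, so the coefficient is at most $C\rho^{3/2}K^2\leq Cs^{-2}$.
\end{proof}

\section{The return probability}\label{global}

\begin{theorem}\label{poincare}
There is a constant $C$ such that $\|f\|^2\leq C\cE(f)$ for every finitely supported function $f$ on the set of plane partitions.
\end{theorem}

We prove this by adding up (\ref{localeq}) over a suitable family of classes. Every plane partition must touch enough of the wedges, and no edge may be used more than a bounded number of times.

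\subsection{Ridges}

For a plane partition $\phi$, a site $x\in\NN^2$ and $q\in(0,\infty)^2$, put
\[
u(q)=\min_{x'\in\NN^2}\big(\phi(x')+q\cdot x'\big),\qquad g_x(q)=g_x^\phi(q)=\phi(x)+q\cdot x-u(q).
\]
So $g_x(q)$ is the height of $\phi$ at $x$ above its supporting plane of gradient $-q$. It is non-negative and convex in $q$.

At \textit{level} $j$ we use
\[
s_j=2^{-j},\qquad\rho_j=s_j^{-1/(1-\delta)},\qquad K_j=\rho_j^\delta=s_j\rho_j.
\]
Let $\eps=\kappa/512$, and fix an even integer $A>2$ with $40/(A/2-1)\leq\eps/2$. We only consider $j\geq j_0$, where $j_0$ is large; in particular $As_{j_0}<\eps_1$.

Call $x$ a \textit{$(j,H)$-ridge} of $\phi$ with slope $q$ if $q\in\Gamma_2$ and $g_x(q\pm w)\leq H$ for some $w$ with $|w|=s_j$. By convexity $g_x(q)\leq H$, and $x$ is also an $(i,H)$-ridge for every $i>j$.

Call $q\in\Gamma_2$ \textit{$j$-terminal} for $\phi$ if there is no site $x$ and no $q'$ with
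\[
|q'-q|=As_j,\qquad g_x(q)\leq20K_j,\qquad g_x(q')\leq20K_j.
\]

\begin{lemma}\label{descent}
Suppose $\phi$ has no $(j_0,\eps K_{j_0})$-ridge. For every $q_*\in\Gamma_1$ there are $j>j_0$ and a $(j,\eps K_j)$-ridge whose slope is $j$-terminal and within distance $As_j$ of $q_*$.
\end{lemma}
\begin{proof}
A site with $g_x(q_*)=0$ is a $(j,\eps K_j)$-ridge with slope $q_*$ for all large $j$. Suppose we have a $(j,\eps K_j)$-ridge whose slope $q$ is not $j$-terminal, and let $x,q'$ witness this. Divide the segment from $q$ to $q'$ into $A/2$ steps $w$ of length $s_{j-1}$. Along it $0\leq g_x\leq20K_j$, so the $A/2-1$ second differences of $g_x$ sum to at most $40K_j$. Hence at some division point $q''$,
\[
2u(q'')-u(q''+w)-u(q''-w)\leq\eps K_j/2\leq\eps K_{j-1}.
\]
Choose $x''$ with $g_{x''}(q'')=0$. The left side equals $g_{x''}(q''+w)+g_{x''}(q''-w)$. So $x''$ is a $(j-1,\eps K_{j-1})$-ridge with slope $q''$.

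Repeat this step. On arrival at level $j$ the slope has moved by at most $A\sum_{i>j}s_i=As_j$, so it stays in $\Gamma_2$. By assumption the procedure stops before level $j_0$.
\end{proof}

A \textit{level-$j$ wedge} is a wedge of scale $\rho_j$ with centre in $\eps\rho_j\ZZ^2$, height in $\eps K_j\ZZ$, slope in $\eps s_j\ZZ^2\cap\Gamma_3$, and $w/s_j$ in a fixed finite $\eps$-net of the unit circle.

\begin{lemma}\label{rounding}
If $x$ is a $(j,\eps K_j)$-ridge of $\phi$ with slope $q$, then $\phi$ belongs to a class of a level-$j$ wedge with slope within $s_j$ of $q$, and touches that wedge at $x$.
\end{lemma}
\begin{proof}
Let $w$ be as in the definition of a ridge. For all sites $x'$,
\[
\phi(x')\geq\phi(x)-\eps K_j-q\cdot(x'-x)+|w\cdot(x'-x)|.
\]
Choose allowed values $y,\tilde q,\tilde w$ within $\eps\rho_j,\eps s_j,\eps s_j$ of $x,q,w$ respectively. Put $z_0=\phi(x)-q\cdot(y-x)$. For $|x'-y|\leq2\rho_j$ the right side above is at least
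\[
z_0-6\eps K_j-\tilde q\cdot(x'-y)+|\tilde w\cdot(x'-y)|.
\]
Take the allowed height $z$ with $6\eps K_j\leq z_0-z<7\eps K_j$. Then $\phi\geq F$ on $B\cup\partial B$, and $v(x)=z_0-z+(\tilde q-q)\cdot(x-y)\leq8\eps K_j=\kappa K_j/64$.
\end{proof}

\subsection{Adding up the costs}

Consider a class of a level-$j$ wedge with slope $\tilde q$. Call it \textit{marked} if some member $\psi$ has an active site which is a $(j,\eps K_j)$-ridge with a slope $q$ within $s_j$ of $\tilde q$. Call it \textit{terminal} if $\psi$ and $q$ can be chosen so that, in addition, $q$ is $j$-terminal for $\psi$. Two members of a class differ by at most $3K_j$ at each site, so
\begin{equation}\label{stable}
|g_x^\phi-g_x^\psi|\leq6K_j\qquad\text{for all members $\phi,\psi$ and all $x\in\NN^2$}.
\end{equation}

\begin{lemma}\label{overlap}
Each edge of the graph of plane partitions lies in at most $C$ terminal classes, counting all wedges of all levels.
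\end{lemma}
\begin{proof}
Let the edge be a flip of $\phi$ at $x$, and put $Z_j=\{q':g_x^\phi(q')\leq14K_j\}$. These sets increase with $j$.

Suppose the edge lies in a terminal class of level $j$ and slope $\tilde q$, witnessed by $\psi$, an active site $x_0$, a slope $q$ and a vector $w$. For $q'\in\{q-w,q,q+w\}$, with $v=\psi-P$,
\[
g_x^\psi(q')=g_{x_0}^\psi(q')+v(x)-v(x_0)+(q'-\tilde q)\cdot(x-x_0)\leq8K_j.
\]
By (\ref{stable}), $Z_j$ contains $q\pm w$. Also $g_x^\psi\leq20K_j$ on $Z_j$. Since $g_x^\psi$ is convex and $q$ is terminal, $Z_j$ lies within distance $As_j$ of $q$. Thus
\[
2s_j\leq\operatorname{diam}Z_j\leq2As_j.
\]
If this holds for two levels $j<i$, then $s_j\leq As_i$. So only boundedly many levels occur. At each of them $\tilde q$ is within $(A+1)s_j$ of a fixed point of $Z_j$, which leaves boundedly many slopes. Since $x$ is active, there are then boundedly many centres and heights.
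\end{proof}

It remains to control the error terms in (\ref{localeq}). Fix a finitely supported $f$. Let $N_j(\phi)$ be the number of sites that are $(j,7K_j)$-ridges of $\phi$, and put $M_j=\sum f^2N_j$.

For given $\phi$ and $x$, there are at most $Cs_j^{-2}\leq C\rho_j^2$ level-$j$ wedges for which $\phi$ lies in a class with $x$ active. By (\ref{stable}), every member of a marked class has an active $(j,7K_j)$-ridge. So, summing over the marked classes of level $j$,
\begin{equation}\label{crude}
\sum_\cC\cE_\cC(f)\leq C\rho_j^2\cE(f),\qquad\sum_\cC\sum_{\phi\in\cC}f(\phi)^2\leq C\rho_j^2M_j.
\end{equation}

\begin{lemma}\label{errors}
If $j_0$ is large enough, then $M_j\leq C\rho_j^6\cE(f)$ for all $j\geq j_0$.
\end{lemma}
\begin{proof}
Fix $k$ such that $\eps K_{j+k}\geq7K_j$ for all $j$, and put $i=j+k$. A $(j,7K_j)$-ridge is an $(i,\eps K_i)$-ridge. By Lemma \ref{rounding}, $\phi$ touches some level-$i$ wedge there, and its class is marked. Each wedge accounts for at most $C\rho_i^2$ sites. So Proposition \ref{local} and (\ref{crude}) give
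\[
M_j\leq C\rho_i^6\cE(f)+C\rho_i^{-6}M_i,
\]
with $C$ independent of $j_0$. Let $M=\sup_{j\geq j_0}\rho_j^{-6}M_j$. This is finite: a $(j,7K_j)$-ridge satisfies $q\cdot x\leq u(q)+7K_j$, so $N_j(\phi)=O(K_j^2)$ for each of the finitely many $\phi$ in the support of $f$. We obtain $M\leq C\cE(f)+C\rho_{j_0}^{-6}M$, and for large $j_0$ the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poincare}]
Fix $j_0$ as above. Suppose $N_{j_0}(\phi)=0$. Consider the wedges which $\phi$ touches and for which its class is terminal. By Lemmas \ref{descent} and \ref{rounding}, the discs of radius $(A+1)s_j$ about their slopes cover $\Gamma_1$. Comparing areas, we get for every $\phi$
\[
1\leq N_{j_0}(\phi)+C\sum_{j>j_0}s_j^2\sum_{\cC}1\{\phi\in\cC\cap\mathcal T\},
\]
where the inner sum is over the terminal classes of level $j$. Multiply by $f(\phi)^2$, sum over $\phi$, and apply Proposition \ref{local}. The factors $s_j^2$ and $s_j^{-2}$ cancel. Using (\ref{crude}) for the error terms,
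\[
\|f\|^2\leq M_{j_0}+C\sum_{\cC\text{ terminal}}\cE_\cC(f)+C\sum_{j>j_0}\rho_j^{-8}M_j.
\]
By Lemmas \ref{overlap} and \ref{errors}, each of the three terms is at most $C\cE(f)$.
\end{proof}

\begin{theorem}\label{return}
Let $d\geq3$. Then $\lambda_d\geq\lambda_3>0$, and for $p=1/2$,
\[
\PP(X_t=O)\leq e^{-\lambda_dt}\text{ for all }t,\qquad\lim_{t\to\infty}\frac1t\log\PP(X_t=O)=-\lambda_d.
\]
For general $p$, the rate $-\lim t^{-1}\log\PP(X_t=O)$ is zero if $p<1/2$, and at least $\lambda_d$ if $p\geq1/2$.
\end{theorem}
\begin{proof}
Theorem \ref{poincare} says that $\lambda_3>0$. For $d\geq4$, the cells of $X_t$ whose last $d-3$ coordinates equal 1 form a plane partition. It evolves like the three-dimensional process with some removals suppressed. If we use the same clocks at each cell, it always contains the three-dimensional process. So its return probability is smaller, and Lemma \ref{davies} gives the claims for $p=1/2$.

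For general $p$ the limit exists by supermultiplicativity, and the rate is non-decreasing in $p$ by the same kind of coupling. If $p<1/2$, the reversible measure $(p/(1-p))^{D(\phi)}$ is summable, since the number of states of volume $n$ is subexponential \cite{BPA}. So the process is positive recurrent and the rate is zero.
\end{proof}

\section{Distance from the origin}\label{distance}

\subsection{The process and its bridge}

\begin{theorem}\label{volume}
Let $d=3$. With probability at least $1-Ce^{-ct}$, the state $X_t$ contains the cube $\{1,\dots,\lfloor c\sqrt t\rfloor\}^3$ and satisfies $D_t\leq Ct^{3/2}$. In particular $D_t$ has order $t^{3/2}$.
\end{theorem}
\begin{proof}
There are at most $e^{Cn^{2/3}}$ plane partitions of volume $n$ \cite{Wright}. For a large fixed $\theta$, (\ref{weighted}) and the Cauchy--Schwarz inequality give $\PP(D_t>n)\leq Ce^{Ct-n^{2/3}}$. This is at most $Ce^{-t}$ for $n=C_2t^{3/2}$ with $C_2$ large.

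Let $\mathcal A$ be the set of states of volume at most $n$ that do not contain the cell $(L,L,L)$. Such a state is determined by its first $L$ slices in each of the three directions. These are $3L$ Young diagrams of total area at most $3n$. There are at most $e^{C\sqrt m}$ diagrams of area $m$, so $|\mathcal A|\leq(n+1)^{3L}e^{C\sqrt{Ln}}$. If $L=\lfloor c\sqrt t\rfloor$ with $c$ small, this is at most $Ce^{\lambda_3t}$. Then
\[
\PP(X_t\in\mathcal A)\leq|\mathcal A|^{1/2}\|p_t\|\leq Ce^{-\lambda_3t/2}.\qedhere
\]
\end{proof}

\begin{theorem}\label{bridge}
Let $d\geq3$ and $a>0$. Then as $t\to\infty$,
\[
\PP\Big(\max_{s\leq t}D_s\leq a\,t^{2d/(d+1)}\,\Big|\,X_t=O\Big)\to1.
\]
So for $d=3$ the bridge has volume $o(t^{3/2})$ throughout $[0,t]$.
\end{theorem}
\begin{proof}
Let $n=\lfloor a\,t^{2d/(d+1)}\rfloor$. A bridge that exceeds volume $n$ must jump at some time from volume $n+1$ to volume $n$. The expected number of such jumps, on the event $X_t=O$, is
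\[
\frac12\int_0^t\sum p_s(\phi)p_{t-s}(\phi')\,ds,
\]
where the sum is over neighbours with $D(\phi)=n+1$ and $D(\phi')=n$. On these states $b\geq c(a)t$. By Lemmas \ref{degree} and \ref{davies}, for $\theta\leq1$ the expectation is at most
\[
Cnt\exp\big(-\lambda_dt+C\theta^2t-2\theta c(a)t\big).
\]
Take $\theta$ small, and divide by $\PP(X_t=O)=e^{-\lambda_dt+o(t)}$.
\end{proof}

\subsection{Ising droplets}

Consider the heat-bath dynamics of the Ising model on $\{1,\dots,L\}^d$, with plus boundary condition and inverse temperature $\beta$. At $\beta=\infty$ each spin is replaced at rate 1 by the majority of its neighbours, with ties broken by a fair coin. For that dynamics let $T_L$ be the time taken to go from all minus to all plus.

\begin{corollary}\label{ising}$\,$
\begin{itemize}
\item[(a)] If $d=3$, then $e^{-t}\leq\PP(T_L>t)\leq Ce^{-ct}$ for all $L$ and all $t\geq CL^2$.
\item[(b)] If $d\geq3$, $L$ is large and $(d+1)\log L\leq\beta<\infty$, the spectral gap lies between $c$ and $1$.
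\end{itemize}
\end{corollary}
\begin{proof}
For (a), the lower bound is the probability that one given clock does not ring. For the upper bound, compare with the dynamics on $\ZZ^3$ started with minus spins on all of $\NN^3$. Its plus spins in $\NN^3$ form the process $X_t$. By attractiveness, $T_L\leq t$ once $X_t$ contains the cube. Apply Theorem \ref{volume}.

For (b) we use the slicing argument of \cite{FSS} and the block decomposition of \cite{CMST}. Order the three-dimensional slices of the cube lexicographically. Once the earlier slices are all plus they stay so, and the next slice becomes plus at least as fast as a three-dimensional cube. So $T_L$ is dominated by a sum of $L^{d-3}$ independent three-dimensional lifetimes. By (a), $\limsup_t t^{-1}\log\PP(T_L>t)\leq-c$, with $c$ independent of $L$.

Minus the generator is similar to a symmetric matrix $H_\beta$. Its diagonal entries are the total jump rates, and its other entries are minus the geometric means of the rates in the two directions. Thus $\|H_\beta-H_\infty\|\leq2L^de^{-\beta}\le 2/L$. The matrix $H_\infty$ splits into blocks of configurations connected by energy-preserving flips. The all-plus configuration is a block with eigenvalue 0. Every other block describes the zero-temperature dynamics killed at the first decrease of energy. This happens no later than the time at which all spins become plus, so its eigenvalues are at least $c$. Hence the second eigenvalue of $H_\beta$ is at least $c-2/L$. The upper bound comes from using a single spin as test function.
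\end{proof}

\section{Further remarks and questions}\label{further}

\begin{enumerate}[(i)]
\item A heuristic calculation shows why $d=3$ is critical. Take $f=e^{-D/L}$. Under the weight $f^2$ a typical state should have linear size $L$ and about $L^{d-1}$ neighbours, so that $\cE(f)/\|f\|^2$ has order $L^{d-3}$. For $d=2$ it pays to be large. For $d=3$ every size has a cost of the same order.

\item Our lower bound for $\lambda_3$ is not explicit. Is the infimum that defines $\lambda_3$ approached by macroscopically rounded corners? If so, we would expect the optimal shape to be that of a large uniform plane partition, and $\lambda_3$ to be proportional to the integral of the interface mobility over all slopes.

\item How large is the bridge? Theorem \ref{bridge} gives only an upper bound. Is the true volume a smaller power of $t$ when $d=3$? For $d\geq4$, is $\lambda_d$ an isolated eigenvalue, so that the symmetric bridge stays near $O$, as the asymmetric bridges of \cite{FM} do?

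\item Fontes, Schonmann and Sidoravicius \cite{FSS} proved stretched exponential bounds for the fixation time of the zero-temperature dynamics started from a sparse product measure of minus spins. Corollary \ref{ising} handles a single droplet. Does the fixation time have an exponential tail for $d\geq3$?
\end{enumerate}

\end{document}
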